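\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\Imm}{{\rm Im}\,}
\newcommand{\varep}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Projective Rigidity of Random 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
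In this paper we prove that the hyperbolic structure on a random closed 3-manifold cannot be deformed as a real projective structure. More precisely, for each $g\geq 3$, a Dunfield--Thurston random Heegaard splitting of genus $g$ is infinitesimally projectively rigid with probability tending to 1. In particular it has no strictly convex deformations, whether by bending or by flexing.
\end{abstract}

\section{Introduction}

The Klein model equips every closed hyperbolic 3-manifold $M$ with a real projective structure. Mostow rigidity prevents this structure from moving among hyperbolic structures, but it may move among projective ones, and by work of Koszul \cite{Koszul} and Benoist \cite{Benoist} all nearby projective structures are strictly convex. One calls $M$ \emph{infinitesimally projectively rigid} if $H^1(\pi_1M,\mathfrak{sl}(4,\R))=0$, where $\pi_1M$ acts through the hyperbolic holonomy. In this case there are no deformations, by a theorem of Weil \cite{Weil}.

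Both behaviors occur. Johnson and Millson \cite{JM} deformed manifolds by bending along totally geodesic surfaces. Other deformations, known as flexing, were found by Cooper, Long and Thistlethwaite \cite{CLT06,CLT07}, and on certain orbifold surgeries by Heusener and Porti \cite{HP} and Ballas \cite{Ballas}. (See \cite{Monroe} for a recent generalization of bending.) On the other hand, only about one percent of the 4500 small manifolds examined in \cite{CLT06,CLT07} deform. On the strength of this experiment and of his own results on two-bridge knots, Ballas \cite{Ballas} suggested that strictly convex deformations are rare. This leads to a basic question: is a typical hyperbolic 3-manifold projectively rigid?

The known rigidity results start from a computation with a particular manifold. Heusener and Porti \cite{HP} showed how to pass from one rigid cusped manifold to infinitely many of its Dehn fillings, and Daly \cite{Daly} has verified further examples by computer. Families obtained by filling a fixed manifold have bounded volume. Bending shows that there can be no general vanishing theorem, and it has not been known how widely rigidity holds (compare the discussion in \cite{BDL}).

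We answer the question in the standard model of random 3-manifolds, due to Dunfield and Thurston \cite{DT}. Let $\Sigma$ be a closed oriented surface of genus $g$ with mapping class group $\Mod$, and let $H$ and $H'$ be handlebodies with boundary $\Sigma$.

\begin{theorem}\label{main}
Let $g\geq3$, and let $\mu$ be a finitely supported probability measure on $\Mod$ whose support generates $\Mod$ as a semigroup. Let $w_n$ be a product of $n$ independent elements with law $\mu$, and let $M_n=H\cup_{w_n}H'$. Then the probability that $M_n$ is hyperbolic and infinitesimally projectively rigid tends to $1$ as $n\to\infty$.
\end{theorem}

The hyperbolicity is due to Maher \cite{Maher}. Since $\mathfrak{sl}(4,\R)$ and $\mathfrak{su}(3,1)$ have the same complexification, \cite{Weil} and \cite{JM} give the following consequence.

\begin{corollary}
With probability tending to $1$, the hyperbolic structure on $M_n$ has no strictly convex deformations, its holonomy is locally rigid in ${\rm PGL}_4(\R)$, ${\rm PGL}_4(\C)$ and ${\rm PU}(3,1)$, and $M_n$ contains no embedded two-sided totally geodesic surface.
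\end{corollary}

The volume of $M_n$ grows linearly \cite{Viaggi}, so there are projectively rigid closed manifolds of arbitrarily large volume. We know of no earlier proof of this fact.

The cohomology in question is the intersection of two half-dimensional subspaces of a twisted cohomology group of $\Sigma$, one from each handlebody. If the coefficients were fixed, one could hope to prove transversality by equidistribution, as is done for finite coefficients in \cite{DT}. The difficulty is that they come from the hyperbolic holonomy, which changes whenever any letter of $w_n$ does. We therefore regard each subspace as a holomorphic function of the holonomy. We show that at most positions in the word these functions belong to a fixed compact family. We then insert a string of large Dehn twists at such a position, and use Ax's transcendence theorem \cite{Ax} to show that the change in the holonomy cannot cancel the motion of the subspaces.

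Several ideas are borrowed. That the filling slope governs rigidity comes from \cite{HP}. Lemma \ref{simple} uses the twisting technique of Bridgeman, Canary and Labourie \cite{BCL}, and Proposition \ref{span} is modeled on accessibility arguments in control theory. Lemma \ref{volume} is a uniform version of a theorem of Francaviglia and Savini \cite{FS}, and rests on \cite{BCG}. Doubling exponents come from the theory of unique continuation \cite{DF}, and our pivots are a simple relative of Gou\"ezel's \cite{Gouezel}.

The proof gives no rate of convergence, and it needs $g\geq3$ in Lemma \ref{simple} and for aperiodicity of the walk. We ask the following.

\begin{question}
Does Theorem \ref{main} hold in genus two? Is the probability of failure exponentially small?
\end{question}

The paper is organized as follows. Section \ref{flows} treats twisted cohomology and twist flows. Section \ref{cusped} gives uniform estimates for deformations of cusped manifolds, and Section \ref{doubling} uses them to bound doubling exponents. In Section \ref{surgery} we prove a uniform rigidity theorem for Dehn fillings, and in Section \ref{random} we deduce Theorem \ref{main}.

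\section{Infinitesimal Deformations and Twist Flows}\label{flows}

Throughout, $g\geq3$, $d=3g-3$, $\pi=\pi_1\Sigma$ and $G={\rm PSL}_2(\C)$.

\subsection{Twisted cohomology}

Let $M$ be a closed hyperbolic 3-manifold with holonomy $\rho$. There is a splitting $\mathfrak{sl}(4,\R)=\mathfrak{so}(3,1)\oplus\mathfrak v$, and the first summand contributes nothing to $H^1$ by Weil's rigidity theorem. The complexification of $\mathfrak v$ is $\Ad\rho\otimes\Ad\bar\rho$. We will let the two factors vary independently.

Let $X$ be the variety of Zariski dense characters $\pi\to G$ that lift to ${\rm SL}_2(\C)$. It is smooth and irreducible of dimension $2d$ \cite{Goldman88}. Let $\X$ be the complement of the diagonal in $X\times X$. For $(\rho,\rho')\in\X$ the module $V=\Ad\rho\otimes\Ad\rho'$ has no invariant vectors. The spaces $H^1(\pi,V)$ therefore form an algebraic vector bundle $E\to\X$ of rank $6d$, symplectic by Poincar\'e duality, whose total space has dimension $10d$. A mapping class acts on $E$ by precomposition. We fix a Hermitian norm on $E$.

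We picture a Heegaard splitting vertically, and call a marked handlebody a \emph{bottom} or a \emph{top} according to the side of $\Sigma$ on which it lies. We write $Hf$ and $fH'$ for the results of changing the marking by $f$, so that
\[
H\cup_{f_1f_2}H'=Hf_1\cup f_2H'.
\]
If $\rho$ and $\rho'$ extend over a handlebody, then the cohomology of that handlebody is a subspace $L\subset H^1(\pi,V)$ of dimension $3d$. Since $\pi$ surjects onto $\pi_1M$, the manifold $M=H\cup H'$ is infinitesimally projectively rigid as soon as the subspaces from $H$ and $H'$ are transverse at $(\rho,\bar\rho)$.

\subsection{Twist flows}

A point $e=(\rho,\rho',[c])$ of $E$ may be regarded as a conjugacy class of homomorphisms $\pi\to(G\times G)\ltimes(\mathfrak{sl}_2\otimes\mathfrak{sl}_2)$. Let $\gamma$ be a simple closed curve. Choose logarithms $x,x'$ of $\rho(\gamma),\rho'(\gamma)$, with complex lengths $\lambda,\lambda'$, and put $A={\rm ad}\,x\otimes1+1\otimes{\rm ad}\,x'$. The eigenvalues of $A$ are $a\lambda+a'\lambda'$ with $a,a'\in\{-1,0,1\}$, and we assume that none lies in $2\pi i\Z\setminus\{0\}$. The elements
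\begin{equation}\label{centralizer}
\Big(e^{kx},\ e^{kx'},\ \frac{e^{kA}-1}{e^A-1}\,c(\gamma)\Big),\qquad k\in\C,
\end{equation}
form a one-parameter subgroup through the image of $\gamma$. Cutting along $\gamma$ and regluing by \eqref{centralizer} defines the \emph{twist flow} $\Phi^k_\gamma$. It is linear on fibers, and for $k\in\Z$ it is the action of the Dehn twist $T_\gamma^k$. We write $Y_\gamma$ for its generator.

On $X$, twisting along $\gamma$ is a reparameterization of the Hamiltonian flow of $\tr\,\gamma$ \cite{Goldman86}. The traces of non-separating simple curves generate the trace ring of $\pi$ \cite{Bullock}, so their Hamiltonian vector fields span $TX$ at every point. We need a corresponding statement for the fibers of $E$. Lifting to ${\rm SL}_2(\C)$, put $R=\rho\otimes\rho'$ and
\[
f_\gamma(c)=\tr\big(c(\gamma)R(\gamma)\big).
\]
Call a pair in $\X$ \emph{very general} if $R(\gamma)$ has four distinct eigenvalues for each $\gamma\neq1$, and non-commuting elements of $\pi$ have no common eigenvector under $\rho$ or under $\rho'$. This excludes countably many proper subvarieties.

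\begin{lemma}\label{simple}
At a very general pair, a class $[c]\in H^1(\pi,V)$ with $f_\gamma(c)=0$ for all non-separating simple curves $\gamma$ is zero.
\end{lemma}

\begin{proof}
Consider the representation $(1+\epsilon c)R$ over $\C[\epsilon]/(\epsilon^2)$, and write a dot for the coefficient of $\epsilon$. By hypothesis, non-separating simple curves have constant trace.

Let $S\subset\Sigma$ be a connected subsurface whose complement is a pair of pants, and let $\alpha_1,\alpha_2$ be two of its three boundary curves. Note that $S$ has genus $g-2\geq1$. Choose a point on each $\alpha_i$ and an eigenbasis for the holonomy of $\alpha_i$ there, with eigenvalues $a_i$ for $\alpha_1$ and $b_j$ for $\alpha_2$. Fix a simple arc $y$ from the second point to the first in the pair of pants, and let $x$ be any simple arc in $S$ from the first point to the second. Parallel transport gives matrices $(x_{ij})$ and $(y_{ji})$, whose entries are units because the pair is very general. The curves $x\alpha_2^my\alpha_1^n$ are simple and non-separating, so
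\[
\sum_{i,j}x_{ij}y_{ji}\,a_i^nb_j^m
\]
is constant for all $m,n\in\Z$. By linear independence of exponential polynomials, each $x_{ij}y_{ji}$ is constant. Hence $\xi_{ij}=\dot x_{ij}/x_{ij}$ does not depend on $x$.

Now choose $x=x_1x_2$ crossing a non-separating simple curve $\delta\subset S$ once, and apply this to the simple arcs $x_1\delta^nx_2$. If $\Pi$ is an eigenprojection of $\delta$, the same linear independence shows that the entries of $x_1\Pi x_2$ have logarithmic derivatives $\xi_{ij}$. These entries have the form $p_iq_j$ with $p_i,q_j$ units. Thus $\xi_{ij}=\dot p_i/p_i+\dot q_j/q_j$, and after rescaling the eigenbases all the arcs $x$ have constant matrices. The loops $xx_0^{-1}$, with $x_0$ one fixed such arc, generate $\pi_1S$. So $c$ is a coboundary on $\pi_1S$.

Finally, fix a one-holed torus $T$ and normalize $c$ to vanish on $\pi_1T$. Since $\pi_1T$ has no invariant vector in $V$, the cocycle vanishes on $\pi_1S$ for every $S$ as above that contains $T$. Each standard generator of $\pi$ lies in such an $S$, so $c=0$.
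\end{proof}

Fix pants decompositions $P$ and $Q$ with no curve in common, such that the Dehn twists along $P\cup Q$ generate $\Mod$. These are obtained by dividing the Humphries curves \cite{FM} into two multicurves and extending each. A \emph{round} is a list of the curves of $P$ followed by those of $Q$. Let $\gamma_1,\dots,\gamma_\nu$ consist of $(20d+1)^2$ rounds followed by the curves of $P$.

We use the following form of Ax's theorem \cite[Thm 3]{Ax}. If $h_1,\dots,h_m$ are holomorphic functions on a domain, linearly independent over $\Q$ modulo constants, then the transcendence degree of $\C(h_1,\dots,h_m,e^{h_1},\dots,e^{h_m})$ is at least $m$ plus the rank of their Jacobian.

\begin{proposition}\label{span}
Let $U\subset\C^\nu$ be a domain, and let $e_0,\dots,e_\nu:U\to E$ be holomorphic maps avoiding the zero section, with $e_j(k)=\Phi_{\gamma_j}^{k_j}(e_{j-1}(k))$. Let $\lambda_j,\lambda_j'$ be the complex lengths used in the $j$th flow. Suppose that the $4\nu$ functions $\lambda_j$, $k_j\lambda_j$, $\lambda_j'$, $k_j\lambda'_j$ are linearly independent over $\Q$ modulo constants. Let $Y_j(k)$ be the image of $Y_{\gamma_j}(e_{j-1}(k))$ under the derivative of $\Phi_{\gamma_\nu}^{k_\nu}\circ\dots\circ\Phi^{k_j}_{\gamma_j}$, taken with $k$ fixed. Then for generic $k$ the vectors $Y_j(k)$ span $T_{e_\nu(k)}E$.
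\end{proposition}

\begin{proof}
Suppose not. After shrinking $U$, there are holomorphic non-zero covectors $p_j(k)$ at $e_j(k)$, carried to one another by the flows, with $p_{j-1}(Y_{\gamma_j})=0$.

We first describe the flows algebraically. Write $e^{kx}$ projectively as $(1-y)I+y\rho(\gamma)/\tr\rho(\gamma)$, and define $y'$ similarly. Off the kernel of $A$, the operator in \eqref{centralizer} is rational in $\rho(\gamma)$, $\rho'(\gamma)$, $y$ and $y'$. On the kernel it is multiplication by $k$. Thus $\Phi_\gamma^k(e)=M_\gamma(e,y,y',k)$, where $M_\gamma$ is a rational map that makes sense for independent values of $y,y',k$. When $k$ is fixed, the variation of $y$ with $e$ is given by $d\log e^{k\lambda}=k\,d\log e^\lambda$, which is rational in $(e,y,k)$, and likewise for $y'$. So the action on covectors also comes from a rational map
\[
\widehat M_\gamma:T^*E\times\C^3\dashrightarrow T^*E.
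\]
This map is the identity at $(0,0,0)$ and the Dehn twist at $(1,1,1)$. It is regular at these parameters provided that $e^{2\lambda}$, $e^{2\lambda'}$ and $e^{\lambda\pm\lambda'}$ differ from 1, which holds generically on $U$ by hypothesis. If $Z_\gamma,Z'_\gamma,Z''_\gamma$ are the partial derivatives of $M_\gamma$ in $y,y',k$ at $(0,0,0)$, then
\begin{equation}\label{generator}
Y_\gamma=a\lambda Z_\gamma+a'\lambda'Z_\gamma'+Z_\gamma'',
\end{equation}
where $a,a'$ are non-zero algebraic functions of $e$. The field $Z''_\gamma$ is vertical. It equals $f_\gamma(c)\,n_\gamma$, where $n_\gamma$ is a non-zero multiple of the Poincar\'e dual of $f_\gamma$.

Let $K_j$ be the algebraic closure of the field generated by the coordinates of $(e_0,p_0)$ and by $y_l,y_l',k_l,\lambda_l,\lambda_l'$ for $l\leq j$. It contains the coordinates of $(e_j,p_j)$. The transcendence degree of $K_0$ is at most $20d$, and each step adds at most 5. The field $K_\nu$ contains our $4\nu$ functions and their exponentials, and their Jacobian has rank $\nu$. By Ax's theorem its transcendence degree is at least $5\nu$. Hence all but at most $20d$ steps add exactly 5, and there are $20d+1$ consecutive rounds in which every step does so.

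Let $\OO_j\subset T^*E$ be the Zariski closure of the image of $(e_j,p_j)$, an irreducible variety. During these rounds $y_j,y_j',k_j$ are algebraically independent over $K_{j-1}$, so $\OO_j$ is the closure of $\widehat M_{\gamma_j}(\OO_{j-1}\times\C^3)$. In particular it contains $\OO_{j-1}$. For dimension reasons, $\OO_j$ is equal to a single variety $\OO$ throughout one of the rounds. Then $\OO$ is invariant under $\widehat M_\gamma$ for every $\gamma\in P\cup Q$, and hence under $\Mod$. Since $\lambda_j,\lambda_j'$ are algebraically independent over $K_{j-1}$, equation \eqref{generator} gives
\[
p(Z_\gamma)=p(Z_\gamma')=f_\gamma(c)\,p(n_\gamma)=0\quad\text{on }\OO
\]
for $\gamma\in P\cup Q$. By $\Mod$-invariance, this and the invariance under $\widehat M_\gamma$ hold for every non-separating $\gamma$.

The closure of the image of $\OO$ in $\X$ is therefore tangent to the Hamiltonian fields of all these traces, on each factor separately, so it is all of $\X$. Thus Lemma \ref{simple} applies at a very general point of $\OO$. As $\OO$ is irreducible and $\Mod$-invariant, either $f_\gamma(c)=0$ on $\OO$ for all non-separating $\gamma$, or $p(n_\gamma)=0$ on $\OO$ for all of them. In the first case $[c]=0$, contrary to hypothesis. In the second case $p$ kills the vertical space, since the $n_\gamma$ span it. As $p$ also kills all $Z_\gamma$ and $Z'_\gamma$, it is zero. This is again a contradiction.
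\end{proof}

\section{Deformations of Cusped Manifolds}\label{cusped}

In this section we deform cusped manifolds by a definite amount, with estimates that do not depend on the manifold. We use $N$ for an orientable cusped hyperbolic 3-manifold of finite volume.

\subsection{Representations of nearly maximal volume}

\begin{lemma}\label{volume}
Given $\varep,R,\delta>0$ there is $\eta>0$ with the following property. Let $N=\HH^3/\Gamma$, and let $\rho:\Gamma\to G$ satisfy $\Vol(\rho)>\Vol(N)-\eta$. Then one can assign an isometry $g_x$ to each $x\in\HH^3$ lying over the $\varep$-thick part, so that $g_{\gamma x}=\rho(\gamma)g_x\gamma^{-1}$, and so that $g_x^{-1}g_y$ moves each point of $B(x,1)$ by less than $\delta$ whenever $d(x,y)\leq R$.
\end{lemma}

\begin{proof}
For small $\eta$ the volume of $\rho$ is positive, so $\rho$ is non-elementary. We use the following facts from \cite[\S\S2--3]{FS}. There is a measurable equivariant map $\varphi:\partial\HH^3\to\partial\HH^3$. Taking barycenters of the images of the visual measures gives an equivariant map $F:\HH^3\to\HH^3$, with $J=|\det dF|\leq1$ and $\Vol(\rho)\leq\int_NJ$. At a point $x'$, identify the spheres at infinity with the unit tangent spheres at $x'$ and $F(x')$, and put
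\[
A_1=\int\varphi(\theta)\varphi(\theta)^Td\theta,\qquad A_2=\int\varphi(\theta)\theta^Td\theta.
\]
Then $(I-A_1)\,dF=2A_2$, and $A_1\to I/3$ as $J(x')\to1$.

Since $\int_N(1-J)<\eta$, each thick point $x$ lies within $\varep$ of a point $x'$ where $J(x')$ is close to 1, uniformly in $N$. We choose $x'$ equivariantly. Cauchy--Schwarz gives $\|A_2\|^2\leq\|A_1\|/3$, while $|\det 3A_2|$ is close to 1. So $3A_2$ is close to an orthogonal matrix $O$, and
\[
\int|\varphi(\theta)-O\theta|^2d\theta=2-2\,\tr(O^TA_2)
\]
is small. Let $g_x$ be the isometry taking $x'$ to $F(x')$ with derivative $O$. Seen from $x$, the map $g_x^{-1}\varphi$ is close to the identity in measure. If $d(x,y)\leq R$ then so is $g_y^{-1}\varphi$, and hence so is $g_x^{-1}g_y$. A M\"obius transformation that is close to the identity in measure is close to it in ${\rm Isom}(\HH^3)$.
\end{proof}

In particular, the holonomy of any collection of loops of bounded length at a thick point changes very little, up to conjugacy. We apply this only along connected families starting at the complete structure, and there continuity of the cusp shapes shows that the $g_x$ preserve orientation.

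\subsection{Dehn filling}

We recall a theorem of Hodgson and Kerckhoff. A surgery coefficient for $N$ is a tuple $c=(c_j)$ with $c_j\in H_1(T_j,\R)\cup\{\infty\}$, where the $T_j$ are the cusp tori. Let $L(c_j)$ be the length of $c_j$ when $T_j$ is scaled to have area 1, and set $L(c)^{-2}=\sum L(c_j)^{-2}$.

\begin{theorem}[{\cite[Thms 1.4, 5.11, 5.12]{HK}}]\label{HK}
If $L(c)>7.6$, then the complete structure on $N$ can be deformed radially to a structure with surgery coefficient $c$. The loss of volume is bounded by a universal function of $L(c)$ that tends to $0$ as $L(c)\to\infty$. Where all the $c_j$ are finite, these structures lie in a complex manifold of deformations that is locally parameterized by $c$.
\end{theorem}

Choose a basis $(\ell_j,m_j)$ for each cusp, and let $\sigma_j$ be the cusp shape. Near the complete structure, Thurston's deformations $\rho_u$ are parameterized by the complex lengths $u_j$ of the $\ell_j$. The complex length of $m_j$ is $\sigma_j(u)u_j$, and both $\sigma_j(u)$ and the character of $\rho_u$ are even in each variable \cite{NZ}.

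\begin{proposition}\label{uniform}
Suppose that $N$ has at most $m$ cusps, whose shapes lie in a compact subset $\mathcal K$ of the upper half plane, and let $\eta>0$. There are constants $r_0$ and $K$, depending only on $m$, $\mathcal K$ and $\eta$, such that the following hold.
\begin{enumerate}
\item The family $\rho_u$ extends holomorphically to $|u_j|<r_0$, where it satisfies $\Vol(\rho_u)>\Vol(N)-\eta$ and $|\sigma_j(u)-\sigma_j|<\eta$.
\item If $k_j\in\Z\cup\{\infty\}$ and $|k_j|\geq K$, then the filling along the slopes $m_j+k_j\ell_j$ is hyperbolic. Its holonomy is $\rho_u$, where $u$ is the unique small solution of $u_j=2\pi i/(k_j+\sigma_j(u))$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $c_j=p_j\ell_j+q_jm_j$ put $\zeta_j=2\pi i/(p_j+q_j\sigma_j)$. If $r_0$ is small, Theorem \ref{HK} gives a structure for each $\zeta$ with $0<|\zeta_j|\leq2r_0$. It depends continuously on $\zeta$ and has nearly maximal volume. By Lemma \ref{volume}, the holonomies of $\ell_j$ and $m_j$ are close, up to conjugacy, to the translations by $1$ and $\sigma_j$. They commute, so their principal logarithms are proportional, with a ratio $\sigma_j(\zeta)$ close to $\sigma_j$. Since $u_j=2\pi i/(p_j+q_j\sigma_j(\zeta))$, we may assume that $|u_j/\zeta_j-1|\leq1/10$.

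It follows that $\zeta\mapsto u$ is proper and of degree one over the punctured polydisc $0<|u_j|<r_0$. It is holomorphic for the complex structure on the deformation space, so it is biholomorphic there. The inverse is a holomorphic family of characters. By Lemma \ref{volume} this family is bounded, so it extends over the coordinate hyperplanes. This proves (1).

For large $K$ the equations in (2) define a contraction. When all $k_j$ are finite, the solution is the structure given by Theorem \ref{HK}. If some $k_j$ are infinite, the filling is still hyperbolic by that theorem, and its holonomy is the limit of those of its long fillings.
\end{proof}

\subsection{A normal form}

For small $t\in\C^d$, each pair of pants of $P$ has a representation close to that of the thrice-punctured sphere in which the $j$th curve of $P$ has complex length $u_j=\pm\sqrt{t_j}$. These representations, and elements of ${\rm PGL}_2$ that glue them together, can be chosen holomorphic in $t$ and real for real $t$. Twisting the result along the $j$th curve for time $\tau_j$, using principal logarithms, gives a character $\pp(t,\tau)\in X$. These are the usual plumbing coordinates. We have $\overline{\pp(t,\tau)}=\pp(\bar t,\bar\tau)$. The character determines $t$, and it determines $\tau_j$ modulo $2\pi i/u_j$ (exactly, if $u_j=0$). The same construction applies to $Q$.

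By a \emph{piece} we mean a finite volume hyperbolic manifold with totally geodesic boundary, of one of the following kinds:
\begin{itemize}
\item a bottom or a top, with rank one cusps along $P$ or $Q$;
\item $\Sigma\times I$, with cusps along $P$ at one end and $Q$ at the other;
\item the manifold $W(f)=\Sigma\times I$, with cusps along $P$ at the lower end and $f(P)$ at the upper end, the upper end being marked by $f$.
\end{itemize}
By Thurston's hyperbolization theorem, $W(f)$ exists if $P$ and $f(P)$ share no curve. A handlebody is a piece if its pants curves are at distance at least 3 from its meridians in the curve complex. Unless we say otherwise, a handlebody has its cusps along $P$.

Each end of a piece has holonomy $\pp(0,\tau)$, or its analogue for $Q$, and we call $\tau$ the \emph{parameter} of that end. Truncate the cusps where the pants curves have length 1. The end then consists of truncated thrice-punctured spheres joined by flat annuli of height $|\Imm\tau_j|$, with twist ${\rm Re}\,\tau_j$. We orient so that $\Imm\tau_j>0$ when the piece lies below the surface. Each height $h$ is at least $1/4$. Indeed, the half plane $\Imm z>h$ must be disjoint from its image under the element $z\mapsto z/(4z+1)$ of the adjacent pants group.

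If a piece with parameter $\tau^-$ is glued below one with parameter $\tau^+$, the resulting torus cusps have shapes $\sigma_j=\tau_j^--\tau_j^+$. Here $\ell_j$ is the pants curve, and filling along $m_j+k_j\ell_j$ inserts the $k_j$th power of its Dehn twist. We write $T_P^k$ for the product of these twists.

A piece is \emph{$B$-tame} if its parameters satisfy $|\tau_j|\leq B$. The truncated ends of $B$-tame pieces have uniformly bounded geometry as marked surfaces. They lie in a uniformly thick part, by the Margulis lemma. We fix handlebody pieces, called \emph{caps}, with which to close off any end.

\begin{lemma}\label{charts}
For every $B$ there is $r>0$ such that each $B$-tame piece $W$ has a holomorphic family of characters through the complete one, parameterized by the squares $t_j$ of the complex lengths of its cusps for $|t_j|\leq r$. On each end the family has the form $\pp(t,\tau(t))$, with $|\tau(t)-\tau(0)|\leq1/8$. The family is unique.
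\end{lemma}

\begin{proof}
Cap off $W$ to obtain $N$, whose cusp shapes lie in a compact set depending on $B$. Apply Proposition \ref{uniform} and restrict to $W$. Lemma \ref{volume} shows that the character of each end moves very little, which gives the estimate on $\tau$. Any other such family can be glued to the families on the caps. It then gives characters of $N$ near the complete one, and these are determined by $t$.
\end{proof}

We call this family the \emph{chart} of $W$. For a holomorphic function $\phi$ put $\phi^*(t)=\overline{\phi(\bar t)}$. For two points $t,t'$ of the chart we consider the pair consisting of the character at $t$ and the complex conjugate of the character at $\bar t'$. On an end this pair is
\begin{equation}\label{pair}
\big(\pp(t,\tau(t)),\ \pp(t',\tau^*(t'))\big).
\end{equation}
Since $\Imm\tau_j$ and $\Imm\tau_j^*$ have opposite signs and size at least $1/8$, for small $r$ these pairs lie in a compact subset of $\X$ depending only on $B$. When $t'=\bar t$ we recover $(\rho,\bar\rho)$.

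\subsection{Transferring cohomology across a product}

Let $|f|$ denote word length in $\Mod$.

\begin{lemma}\label{transfer}
For every $B$ there is $C$ such that, after shrinking $r$, the following holds. If $W(f)$ is $B$-tame, then at every pair of points of its chart, the isomorphism given by $f$ between the fibers of $E$ at the two ends has norm at most $e^{C|f|}$, and so does its inverse.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $B$ and $g$. The volume of $W(f)$ is at most $C|f|$ \cite{Brock}, so it has at most $C|f|$ Margulis tubes. We claim that the lengths $l_\gamma$ of their meridians satisfy
\begin{equation}\label{meridians}
\sum_\gamma l_\gamma\leq C|f|.
\end{equation}
A sufficiently short geodesic $\gamma$ is a simple curve on $\Sigma$. By the Length Bound Theorem of \cite{BCM} and by \cite[\S9]{Minsky}, if $\lambda$ is its complex length then $2\pi i/\lambda$ lies within bounded hyperbolic distance of a number $\omega_\gamma$ of the following form. Its real part is the relative twisting of $P$ and $f(P)$ about $\gamma$. Its imaginary part is 1 plus the sum of the large subsurface distances $d_Y(P,f(P))$, over non-annular $Y$ with $\gamma\subset\partial Y$. The boundary of the tube is a flat torus of bounded systole, similar to $\C/(\Z+(2\pi i/\lambda)\Z)$, and $\Imm(2\pi i/\lambda)$ is bounded below. Hence $l_\gamma\leq C|\omega_\gamma|$, and \eqref{meridians} follows from the distance formula \cite[Thm 6.12]{MM}.

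Let $W_0\cong\Sigma\times I$ be the truncated piece, with ends $\Sigma_0$ and $\Sigma_1$. The complement of the tubes has a triangulation with at most $C|f|$ simplices of bounded size. By tameness, we may assume that the marked triangulations of the ends belong to a fixed finite list. Fill in each tube with a 2-cell, attached along a path of at most $Cl_\gamma$ edges, and a 3-cell. Choose an orthonormal frame at each vertex and carry it by the isometries of Lemma \ref{volume}. This trivializes the coefficients over the vertices, so that for small $r$ the transport along each edge is a bounded matrix of determinant 1. In the coboundary matrix from edges to 2-cells, the rows coming from triangles are bounded, and those coming from a tube have norm at most $e^{Cl_\gamma}$. By Hadamard's inequality and \eqref{meridians}, every minor is at most $e^{C|f|}$.

Choose a maximal forest joining all vertices to $\Sigma_0$. Collapse all the 3-cells through triangles, starting from $\Sigma_1$. The remaining edges and 2-cells outside $\Sigma_0$ index a square submatrix. Its determinant is, up to sign and inversion, the Reidemeister torsion of $(W_0,\Sigma_0)$, and this is $\pm1$ because the pair is a product. A cocycle on $\Sigma_0$ extends to a cocycle on $W_0$ that vanishes on the forest. By Cramer's rule, the extension is at most $e^{C|f|}$ times as large as the original. On the ends, these cochain norms are uniformly comparable to the norm on $E$. This gives the first bound, and the second follows by exchanging the ends.
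\end{proof}

\section{Doubling Exponents}\label{doubling}

We now measure how wildly the cohomology of a handlebody varies over its chart. Fix $B\geq1$, large enough that the caps and the two products joining $P$ to $Q$ are $B$-tame. Let $r$ be the radius provided by Lemmas \ref{charts} and \ref{transfer} for $2B$-tame pieces, and let $\D=\{t\in\C^d:|t_j|\leq r\}$.

Let $H$ be a $2B$-tame bottom or top. The cohomology of $H$ at the pairs \eqref{pair} forms a holomorphic subbundle $L$ of rank $3d$ over $\D^2$. The \emph{doubling exponent} of $H$ is
\[
D(H)=\inf_v\ \log\frac{\sup_{\D^2}\|v\|}{\sup_{(\frac12\D)^2}\|v\|},
\]
where $v$ ranges over the nowhere zero holomorphic sections of the line bundle $\Lambda^{3d}L\subset\Lambda^{3d}E$. We put $D(H)=\infty$ if $H$ is not a $2B$-tame piece. The next result shows that these exponents are bounded on average.

\begin{proposition}\label{telescope}
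There are $b\in\Z^d$ and $C>0$, depending only on $B$ and $g$, with the following property. Let $H_0,H_1,\dots,H_m$ be $2B$-tame bottoms with $H_{a+1}=H_aT_P^bf_a$, where each $W(f_a)$ is $B$-tame. Then
\[
\sum_{a<m}D(H_a)\leq C_0+C\sum_{a<m}|f_a|,
\]
where $C_0$ depends only on $H_0$.
\end{proposition}

\begin{proof}
Let $t$ be the coordinate on the chart of $H_a$, and let $(t,s)$ be the coordinates on the chart of $W(f_a)$, with $s$ belonging to the upper end. Let $\sigma(t,s)$ be the difference of the parameters of the two ends being glued. It is uniformly bounded. If the entries of $b$ are large, then by the contraction principle the equations
\[
t_j=-4\pi^2/(b_j+\sigma_j(t,s))^2
\]
have a unique holomorphic solution $t=\psi_a(s)$, and $\psi_a(\D)\subset\frac12\D$. For this solution, $T_P^b$ carries the character of $H_a$ to that of the lower end of $W(f_a)$. We obtain a family of characters of $H_{a+1}$ parameterized by $s$. By Proposition \ref{uniform}(2), applied to $H_a\cup W(f_a)$ together with a cap, it passes through the complete structure at $s=0$. It is therefore the chart of $H_{a+1}$.

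Choose a nowhere zero section $v_0$ for $H_0$. Define $v_{a+1}(s,s')$ inductively as the image of $v_a(\psi_a(s),\psi_a^*(s'))$ under $T_P^bf_a$. It is a nowhere zero section for $H_{a+1}$. Let $h_a$ and $h_a'$ be the suprema of $\log\|v_a\|$ over $\D^2$ and $(\frac12\D)^2$, respectively. The action of $T_P^b$ is bounded on compact sets, so Lemma \ref{transfer} gives
\[
h_{a+1}\leq h_a'+C|f_a|,\qquad h_m\geq\inf_{\D^2}\log\|v_0\|-C\sum_{a<m}|f_a|.
\]
Since $D(H_a)\leq h_a-h_a'\leq h_a-h_{a+1}+C|f_a|$, summing over $a$ proves the result.
\end{proof}

\section{Rigidity After Surgery}\label{surgery}

For $k\in\Z^\nu$ let $\beta(k)=T_{\gamma_1}^{k_1}\cdots T_{\gamma_\nu}^{k_\nu}$, where the curves are those of Proposition \ref{span}. In this section we show that inserting $\beta(k)$ into a Heegaard splitting usually produces a rigid manifold. The essential point is that the range of $k$ depends on the handlebodies only through their doubling exponents.

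\begin{theorem}\label{block}
Given $D$ and $\varep>0$, there is a finite non-empty set $S\subset\Z^\nu$ with the following property. If $H$ is a bottom and $H'$ is a top with $D(H),D(H')\leq D$, then $H\cup_{\beta(k)}H'$ is hyperbolic for every $k\in S$, and it is infinitesimally projectively rigid for all but at most $\varep|S|$ of them.
\end{theorem}

We begin with an elementary lemma. For $k\in\C^\nu$ we write $1/k$ for the vector of reciprocals.

\begin{lemma}\label{grid}
Let $\mathcal F$ be a compact family of holomorphic functions on a polydisc about $0\in\C^\nu$, none of them identically zero. Given $\varep$ and $K$, there are $c>0$ and a product $S=S_1\times\dots\times S_\nu$ of finite non-empty sets of integers larger than $K$, such that each $F\in\mathcal F$ satisfies $|F(1/k)|\geq c$ for all but at most $\varep|S|$ points $k\in S$.
\end{lemma}

\begin{proof}
We induct on $\nu$, the case $\nu=0$ being clear. Expand $F$ in the last variable. By compactness, each $F$ has a coefficient, of bounded index, that lies in a fixed compact family of non-zero functions of the other variables. Apply the inductive hypothesis to this family, with $\varep/2$ in place of $\varep$. For all but a fraction $\varep/2$ of the resulting grid, the restriction of $F$ to the last variable then lies in a fixed compact family of non-zero functions. Such functions have at most $Z$ zeros in the disc of half the radius, for some $Z$. Choose $S_\nu$ with more than $2Z/\varep$ elements, whose reciprocals lie in this disc. By compactness again, there is $c>0$ such that each restriction is smaller than $c$ in modulus at no more than $Z$ of these reciprocals.
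\end{proof}

\begin{proof}[Proof of Theorem \ref{block}]
Drill out the curves $\gamma_j$, placing the successive copies of $P$ and $Q$ at successive levels. The result is a manifold $N$ with $\nu$ cusps, made of $H$, $H'$ and copies of the two fixed pieces joining $P$ to $Q$. The manifold $H\cup_{\beta(k)}H'$ is a Dehn filling of $N$.

The handlebodies will enter the argument only through a \emph{datum} $(\tau^-,v^-,\tau^+,v^+)$. Here $\tau^-$ and $\tau^+$ are the parameter functions of the charts of $H$ and $H'$. The $v^\pm$ are sections as in Section \ref{doubling}, scaled so that
\begin{equation}\label{normalized}
\sup_{(\frac12\D)^2}\|v^\pm\|=1,\qquad\sup_{\D^2}\|v^\pm\|\leq e^{D+1}.
\end{equation}
Let $\mathcal D$ be the closure of the set of data, for locally uniform convergence on the interiors of $\D$ and $\D^2$. It is compact by Montel's theorem. For a datum in $\mathcal D$, the sections $v^\pm$ satisfy \eqref{normalized}, so they are not identically zero. Where they do not vanish, they define subbundles $L^\pm$ of rank $3d$.

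\emph{A holomorphic function.} A datum and the charts of the two fixed pieces determine a function $\sigma_j(t)$ for each cusp, namely the difference of the parameters on its two sides. These functions are uniformly bounded, and $\Imm\sigma_j\geq1/4$. Put $z=1/k$. On a polydisc about $z=0$ that is independent of the datum, the equations
\[
u_j\big(k_j+\sigma_j(u_1^2,\dots,u_\nu^2)\big)=2\pi i
\]
have a unique small holomorphic solution $u(z)$. Put $u'=u^*$. For the rest of the proof $k$ is complex and all $z_j\neq0$.

The equations say that the flow for time $k_j$ along $\gamma_j$, taken with principal logarithms, changes the $j$th parameter from its value below to its value above. So the composite $\Phi_k$ of these flows carries the pair \eqref{pair} for $\tau^-$ to the pair \eqref{pair} for $\tau^+$, through points of $\X$. These pairs are evaluated at the points $q^-(k),q^+(k)\in\D^2$ given by the squares of $u$ and $u'$ at the first and last levels. Using the symplectic volume on $E$, define
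\[
F(z)=\big(\Phi_k\,v^-(q^-(k))\big)\wedge v^+(q^+(k))\in\C.
\]
In \eqref{centralizer}, the elements $e^{k_jx}=e^{-\sigma_jx}$ and $e^{k_jx'}=e^{-\sigma_j^*x'}$ are bounded. The operator there equals $A(e^A-1)^{-1}\int_0^{k_j}e^{sA}ds$. It grows at most polynomially in $k_j$, since $A$ and the eigenvalues of $k_jA$ are bounded. Hence for some fixed $m$ the function $\widetilde F=(z_1\cdots z_\nu)^mF$ is uniformly bounded. It extends to the polydisc and depends continuously on the datum.

\emph{The function is not identically zero.} We first check the hypothesis of Proposition \ref{span}, with $\lambda_j=u_j$ and $\lambda_j'=u'_j$. The $4\nu$ functions extend over the polydisc. On the $z_j$-axis, those with index other than $j$ are constant. Writing $\sigma=\sigma_j(0)$, we have on this axis, modulo $z_j^3$,
\begin{align*}
u_j&=2\pi i(z_j-\sigma z_j^2),& k_ju_j&=2\pi i-\sigma u_j,\\
u_j'&=-2\pi i(z_j-\bar\sigma z_j^2),& k_ju'_j&=-2\pi i-\bar\sigma u'_j.
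\end{align*}
Suppose that $a_1u_j+a_2k_ju_j+a_3u_j'+a_4k_ju_j'$ is constant, with rational coefficients. Put $\alpha=a_1-a_2\sigma$ and $\alpha'=a_3-a_4\bar\sigma$. The linear and quadratic terms give $\alpha=\alpha'$ and $\alpha\sigma=\alpha'\bar\sigma$. As $\sigma$ is not real, all four coefficients vanish.

So Proposition \ref{span} applies to any local holomorphic non-zero section $e_0(k)$ of $E$ over the initial pair. Differentiating $e_\nu=\Phi_k(e_0)$ gives
\begin{equation}\label{derivative}
Y_j=\partial_je_\nu-d\Phi_k(\partial_je_0).
\end{equation}
Project this equation to $\X$, which has dimension $4d$. The $Y_j$ span, while the two terms on the right lie in subspaces whose dimensions are the ranks of $dq^+$ and $dq^-$. These ranks are at most $2d$, so both maps $q^\pm$ are generically submersions. In particular $v^\pm(q^\pm(k))\neq0$ for generic $k$.

Now suppose that $F\equiv0$. On some open set we can then choose $e_0(k)\neq0$ in $L^-$ so that $e_\nu(k)\in L^+$. The total spaces of $L^\pm$ are submanifolds of $E$ of dimension $5d$. By \eqref{derivative}, every $Y_j$ lies in
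\[
d\Phi_k(T_{e_0}L^-)+T_{e_\nu}L^+.
\]
Both summands contain the non-zero vertical vector $e_\nu$, because $\Phi_k$ is linear on fibers. Their sum therefore has dimension less than $10d$, contradicting Proposition \ref{span}.

\emph{Conclusion.} The functions $\widetilde F$ form a compact family that does not contain 0. Let $S$ be given by Lemma \ref{grid}, with $K$ large enough for Proposition \ref{uniform}(2) to apply to all the manifolds $N$. Take the datum of $H$ and $H'$, and let $k\in S$. The family $\rho_u$ of $N$ restricts to the charts of its pieces, by their uniqueness. So $H\cup_{\beta(k)}H'$ is hyperbolic, and its holonomy $\rho$ is given by $u(1/k)$. As $k$ is real, the initial pair is $(\rho,\bar\rho)$, and as $k$ is integral, $\Phi_k$ is the action of $\beta(k)$. If $F(1/k)\neq0$ then the subspaces from the two handlebodies are transverse, and the manifold is infinitesimally projectively rigid.
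\end{proof}

\section{Random Heegaard Splittings}\label{random}

We now show that Theorem \ref{block} applies at many positions in a random word. Let $(s_m)_{m\in\Z}$ be independent with law $\mu$, and put $w_n=s_1\cdots s_n$. Write $H_m=Hw_m$ and $H_m'=s_{m+1}\cdots s_nH'$, so that $M_n=H_m\cup H_m'$ for $0\leq m\leq n$.

The walk is aperiodic, since a period would give a cyclic quotient of $\Mod$, which is perfect for $g\geq3$ \cite{FM}. Thus any finite subset of $\Mod$ lies in the support of $\mu^{*\ell}$ for all large $\ell$.

Given $B$ and $J$, let $A_m^+$ be the event that for every $m'\geq m+J$, the piece $W(s_{m+1}\cdots s_{m'})$ exists and its lower parameter has entries bounded by $B$. Let $A^-_{m'}$ be the event that for every $m\leq m'-J$, this piece exists and its upper parameter has entries bounded by $B$. Note that $A_m^+$ depends only on the steps after time $m$, and $A_m^-$ only on the steps up to time $m$.

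\begin{lemma}
For large $B$ and $J$, the events $A_m^\pm$ have probability at least $1/2$.
\end{lemma}

\begin{proof}
By Kaimanovich and Masur \cite{KM}, the walk almost surely converges to a uniquely ergodic filling lamination. The multicurves $w_n(P)$ converge projectively to the same lamination, so eventually they share no curve with $P$. The curves of $P$ and $w_n(P)$ have length zero in $W(w_n)$. By Thurston's double limit theorem \cite{Thurston}, the holonomies of the lower ends therefore stay in a compact set. The map $\tau\mapsto\pp(0,\tau)$ is proper, because a curve crossing only the $j$th pants curve has trace a non-constant polynomial in $\tau_j$. So the lower parameters are almost surely bounded. This proves the claim for $A^+$, and the reversed walk gives it for $A^-$.
\end{proof}

Fix such $B$ and $J$, and use this $B$ in Sections \ref{doubling} and \ref{surgery}.

\begin{lemma}\label{start}
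Almost surely, $H_m$ is a $2B$-tame piece for all sufficiently large $m$ for which $A_m^-$ holds.
\end{lemma}

\begin{proof}
The Hempel distance of $M_m$ tends to infinity in probability \cite{Maher}. As $P$ is at bounded distance from the meridians of $H'$, it follows that $H_m$ is a piece with probability tending to 1, and so almost surely for infinitely many $m$.

Fix a large integer $b_0$, and choose $\ell$ so that all $T_P^{b'}$ with $b'\in\{0,b_0\}^d$ lie in the support of $\mu^{*\ell}$. When $H_m$ is a piece, with parameter $\tau$, choose such a $b'$ with $|b_j'+{\rm Re}\,\tau_j|\geq b_0/2$ for all $j$. Given $s_1,\dots,s_m$, the probability that $s_{m+1}\cdots s_{m+\ell}=T_P^{b'}$ and that $A^+_{m+\ell}$ holds is bounded below. By L\'evy's zero-one law, this almost surely happens for some $m$.

Now let $m'\geq m+\ell+J$, and suppose that $A^-_{m'}$ holds. Then $W=W(s_{m+\ell+1}\cdots s_{m'})$ is $B$-tame. Form $N$ from $H_m$, $W$ and a cap. Filling the lower cusps with coefficients $b'$ gives $H_{m'}$ together with the cap. If $\sigma_j$ is the shape of one of these cusps, the square of the normalized length of its slope is
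\[
\frac{|b_j'+\sigma_j|^2}{\Imm\sigma_j}\geq2\,|b_j'+{\rm Re}\,\sigma_j|\geq b_0-2B.
\]
By Theorem \ref{HK}, the filling is hyperbolic and loses as little volume as we wish, provided $b_0$ is large. Its thrice-punctured spheres are totally geodesic, so $H_{m'}$ is a piece. By Lemma \ref{volume}, applied at the upper end of $W$, its parameter is within 1 of the upper parameter of $W$.
\end{proof}

\begin{lemma}\label{average}
There is $C_1$ such that for every $D>0$,
\[
\limsup_{n\to\infty}\frac1n\sum_{m=0}^n\PP\big(A_m^-\text{ and }D(H_m)>D\big)\leq\frac{C_1}D.
\]
The same bound holds with $A_m^+$ and $H_m'$ in place of $A_m^-$ and $H_m$.
\end{lemma}

\begin{proof}
Let $b$ be as in Proposition \ref{telescope}, and choose $\ell$ with $q=\mu^{*\ell}(T_P^b)>0$. Call $m$ a \emph{pivot} if $A_m^-$ holds, $s_{m+1}\cdots s_{m+\ell}=T_P^b$, and $A_{m+\ell}^+$ holds. Fix a residue class modulo $\ell+J$. By the ergodic theorem, the pivots $m_0<m_1<\cdots$ in this class almost surely have positive density, so $m_{a+1}/m_a\to1$. By Lemma \ref{start}, after discarding finitely many of them we may assume that each $H_{m_a}$ is $2B$-tame.

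We have $H_{m_{a+1}}=H_{m_a}T_P^bf_a$, where $f_a$ is the product of the intervening steps. The piece $W(f_a)$ is $B$-tame, by the events $A^+_{m_a+\ell}$ and $A^-_{m_{a+1}}$. Proposition \ref{telescope} now shows that almost surely
\[
\limsup_{n\to\infty}\frac1n\,\#\{a:m_a\leq n,\ D(H_{m_a})>D\}\leq\frac CD,
\]
where $C$ is not random. Take expectations using Fatou's lemma, and sum over the residue classes. The event that $A_m^-$ holds and $D(H_m)>D$ depends only on the steps up to time $m$. It is therefore independent of the other two conditions defining a pivot, which together have probability at least $q/2$. This proves the first statement. The second follows by turning the picture upside down and applying the same argument to the reversed walk.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal B_n$ be the event that $M_n$ fails to be hyperbolic and infinitesimally projectively rigid. Fix $D$ and $\varep$, and let $S$ be given by Theorem \ref{block}. By aperiodicity, there are $\ell$, $\kappa>0$ and a function $\chi:({\rm supp}\,\mu)^\ell\to[0,1]$ such that multiplication pushes $\chi\,\mu^{\otimes\ell}$ forward to $\kappa$ times the law of $\beta(k)$, with $k$ uniform in $S$. Put
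\[
I_m=\mathbf 1_{A_m^-}\cdot\chi(s_{m+1},\dots,s_{m+\ell})\cdot\mathbf 1_{A^+_{m+\ell}}.
\]
This sequence is stationary and ergodic. Its three factors are independent, so its mean $\iota$ is at least $\kappa/4$.

For $0\leq m\leq n-\ell$, condition on all the steps except $s_{m+1},\dots,s_{m+\ell}$. This fixes $H_m$, $H'_{m+\ell}$ and the two indicator functions. If both doubling exponents are at most $D$, then Theorem \ref{block} applies. Hence
\begin{align*}
\mathbb E\big[I_m\mathbf 1_{\mathcal B_n}\big]\leq\varep\iota&+\kappa\,\PP\big(A_m^-\text{ and }D(H_m)>D\big)\\
&+\kappa\,\PP\big(A^+_{m+\ell}\text{ and }D(H'_{m+\ell})>D\big).
\end{align*}
Average over $m$. By the ergodic theorem, the average of the $I_m$ converges to $\iota$ in $L^1$. Dividing by $\iota$ and applying Lemma \ref{average}, we find that
\[
\limsup_{n\to\infty}\PP(\mathcal B_n)\leq\varep+\frac{8C_1}{D}.
\]
The constant $C_1$ depends on neither $D$ nor $\varep$, so $\PP(\mathcal B_n)\to0$.
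\end{proof}

\end{document}
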